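# Sharp radial projection bounds in $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X,Y\subset\mathbb R^d$ be Borel sets with $\dim X>k-1$, and suppose $X$ is not contained in a $k$-plane. We prove that
$$\sup_{x\in X}\dim\pi_xY\ge\min\Big\{\dim Y,\ \frac{\dim X+\dim Y}{2},\ k\Big\}.$$
This improves Ren's radial projection theorem. Together with the trivial bound $\dim Y-1$, it is optimal. We also determine the optimal bound when the centres have any positive dimension and satisfy a power decay condition near $k$-planes. This gives the sharp form of the Bourgain–He theorem for projections onto hyperplanes.

## 1. Introduction

Write $\pi_x(y)=(y-x)/|y-x|$ and $\pi_xY=\pi_x(Y\setminus\{x\})$. Throughout, $\dim$ is Hausdorff dimension, $1\le k\le d-1$, planes are affine, and $H^{(r)}$ is the open $r$-neighbourhood of $H$. An *$s$-Frostman measure* is a compactly supported probability measure with $\mu(B(z,r))\le Cr^s$ for all balls.

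### Previous results

Let $s=\dim X$, $t=\dim Y$ and $R(X,Y)=\sup_{x\in X}\dim\pi_xY$. Trivially $R\ge t-1$.

* Ren [R, Theorem 1.1] proved that $R\ge\min\{s,t\}$ if $s,t\le k$ and $X$ is not contained in a $k$-plane. The planar case is due to Orponen, Shmerkin and Wang [OSW].
* For $t\in(k,k+1]$, Bright, Fu and Ren [BFR], building on [OSW] and [BG], proved $R\ge\min\{s+t-k,k\}$.
* For $d=2$, Csörnyei and Stull [CS1] proved $R\ge\min\{t,(s+t)/2,1\}$ if $s>0$ and $X$ is not contained in a line.
* Cholak et al. [C+] found the sharp exceptional set estimate for orthogonal projections onto hyperplanes. Projectively, this is the case of Theorem A below in which $X$ lies in a hyperplane disjoint from $Y$.
* For measures on directions with power decay near proper subspaces, He [H], extending Bourgain's theorem, showed that projections onto hyperplanes have dimension at least $\frac{d-1}{d}t+\varepsilon$ when $0<t<d$. Here $\varepsilon>0$ is not explicit. Shmerkin [S] proved a radial analogue.
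* Under a stronger, local non-concentration condition at every scale, Cohen, Shmerkin, Wang and Zakharov [CSWZ] obtain the full Marstrand–Mattila bound. We assume nothing of this kind.

### New results

**Theorem A.** *Let $X,Y\subset\mathbb R^d$ be Borel with $\dim X>k-1$. Suppose that $X$ lies in no $k$-plane or, more generally, that $\dim(Y\setminus H)=\dim Y$ for every $k$-plane $H\supset X$. Then*
$$\sup_{x\in X}\dim\pi_xY\ge\min\Big\{\dim Y,\ \frac{\dim X+\dim Y}{2},\ k\Big\}.$$

Taking $k=\lceil s\rceil$ recovers Ren's theorem. In the range $k-1<s<t<2k-s$, the earlier bounds for general sets in $\mathbb R^d$, $d\ge3$, give $\max\{s,s+t-k\}$. Theorem A gives the strictly larger value $(s+t)/2$.

More is true when the centres avoid $k$-planes quantitatively. Define
$$F_k(s,t)=\min\Big\{t,\ k,\ \min_{1\le m\le k}\frac{mt+\max\{s,k-m\}}{m+1}\Big\}.$$
We have $F_k(s,s)=\min\{s,k\}$. If $s\ge k-1$, then $F_k(s,t)=\min\{t,(s+t)/2,k\}$, and this equals $\min\{t,k\}$ if $s\ge k$.

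**Theorem B.** *Let $\mu$ be $s$-Frostman on $\mathbb R^d$ with $s>0$, and let $Y$ be Borel. Suppose that for each $y\in Y$ there are $C,\kappa>0$ with*
$$\mu(H^{(r)})\le Cr^\kappa\quad\text{for all $r>0$ and all $k$-planes } H\ni y.\tag{1}$$
*Then $\dim\pi_xY\ge F_k(s,\dim Y)$ for $\mu$-almost every $x$.*

For example, if $X$ is a Borel subset of the moment curve in $\mathbb R^3$ with $s>0$, then $R(X,Y)\ge\min\{t,\frac{2t+s}3,\frac{t+1}2\}$ for every Borel $Y$.

**Corollary.** *Let $\mu$ be $s$-Frostman on $S^{d-1}$ with $s>0$. Suppose that $\mu(V^{(r)})\le Cr^\kappa$ for some $\kappa>0$ and all $k$-dimensional linear subspaces $V$. Then for every Borel $E\subset\mathbb R^d$ and $\mu$-almost every $\theta$, the orthogonal projection of $E$ onto $\theta^\perp$ has dimension at least $F_k(s,\dim E)$.*

For $k=d-1$ this is the setting of He's theorem. All three statements are sharp.

**Theorem C.** *Let $0<s\le k$, $0<t<d$ and $\varepsilon>0$. There are a compact set $X\subset\mathbb R^d$ contained in no hyperplane, an $s$-Frostman measure $\mu$ on $X$, and a compact set $Y$ with $\dim Y\ge t$, such that (1) holds and*
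$$\dim\pi_xY\le\max\{F_k(s,t),\,t-1\}+\varepsilon\qquad\text{for all }x\in X.$$

Passing to subsets, we obtain a complete answer under Ren's hypothesis. Let $0<s\le d-1$ and $0<t<d$. The infimum of $R(X,Y)$, over Borel sets of dimensions $s$ and $t$ with $X$ in no $\lceil s\rceil$-plane, equals
$$\max\Big\{t-1,\ \min\Big\{t,\frac{s+t}2,\lceil s\rceil\Big\}\Big\}.$$
The infimum is unchanged if $X$ is required to lie in no hyperplane. In our examples $\mu$ lives on a $k$-plane disjoint from $Y$. We do not claim optimality when (1) is assumed for all $k$-planes.

### Method

The only deep input is the planar Furstenberg estimate of Ren and Wang [RW]. In particular, we do not use Ren's theorem.

The main new step is a recursion (§4). If $a$ is the dimension of the radial projection, then projecting from a second centre gives
$$2a\ge t+F_{k-1}(s,a).$$
For $s\le k-1$ this already yields the sharp bound. For $s,t>k-1$ it yields $a>k-1$, which is what is needed to slice down to the case $k=1$.

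Several ingredients come from earlier work. The case $k=1$ follows the argument of [CS1], rewritten without Kolmogorov complexity. Slicing is used for related purposes in [SW], [OSW], [C+] and [CS2]. The count in §4 is a submodularity inequality; see [BHZ] for other uses of such inequalities in projection theory.

## 2. A single-scale formulation

Fix dyadic numbers $\delta=\delta_n\to0$ and a free ultrafilter on $\mathbb N$. In §§2–5 every object depends on $n$ unless it is called *fixed*. Each assertion is meant to hold for a set of $n$ in the ultrafilter. Ambient dimensions, exponents, and the constants in $\lesssim$, $\sim$, $O(\cdot)$ are fixed.

Write $A\lessapprox B$ if $A\le KB$ for a non-random $K$ such that $K\le\delta^{-\varepsilon}$ for every fixed $\varepsilon>0$. Write $A\approx B$ if both $A\lessapprox B$ and $B\lessapprox A$. Random variables take values in standard Borel spaces, and all dependences are measurable. Balls are closed.

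An event $E$ is *large* if $P(E)\gtrapprox1$. Otherwise it is *negligible*, which means that $P(E)\le\delta^c$ for some fixed $c>0$. A random variable $M\ge0$ is *tame* if $\{M>\delta^{-\varepsilon}\}$ is negligible for every fixed $\varepsilon>0$. We use three elementary facts.

* If a union of $\lessapprox1$ events is large, then one of them is large.
* If $E$ is large and $M$ is tame, then $E\cap\{M\le K\}$ is large for some $K\lessapprox1$. Indeed, take the least $K\ge1$ with $P(M>K)\le P(E)/2$.
* If $\mathbb E(M\mid v)$ is tame, then so is $M$, by Markov's inequality.

To *refine* means to condition on a large event. This multiplies probabilities by $\lessapprox1$, so tame variables stay tame.

Let $z$ be a random vector and $v$ a random variable. We say that $z$ is *$(N,r)$-covered given $v$* on an event if $z\in S(v)$ on that event, where $S(v)$ is a union of at most $N$ dyadic $r$-cubes. Here $N$ and $r$ are non-random.

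**Definition.** $D(z\mid v)$ is the largest fixed $s\ge0$ with the following property: whenever $r\in[\delta,1]$ is dyadic and $z$ is $(N,r)$-covered given $v$ on a large event, we have $N\gtrapprox r^{-s}$.

The quantity $D(z\mid v)$ does not decrease if we refine, or if we replace $v$ by a function of $v$. It does not increase if we apply to $z$ a map that depends on $v$ and has Lipschitz constant $\lessapprox1$.

**Lemma 2.1.**

(i) *If $D(z\mid v)\ge s$ and $\mu_v$ is any family of probability measures, then $M=\sup_{r\ge\delta}r^{-s}\mu_v(B(z,r))$ is tame. Moreover, for $0\le m\le s$ and $\delta\le r\le2$,*
$$\int_{B(z,r)}(|z-z'|+\delta)^{-m}\,d\mu_v(z')\lessapprox Mr^{s-m}.$$

(ii) *Suppose the law of $(v,z)$ is $\lessapprox\lambda(dv)\mu_v(dz)$, where $\lambda$ has mass $\lessapprox1$ and the $\mu_v$ are finite measures. If $r^{-s}\mu_v(B(z,r))$ is tame for each $r\in[\delta,1]$, then $D(z\mid v)\ge s$.*

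*Proof.* (i) At most $O(\delta^\varepsilon r^{-s})$ dyadic $r$-cubes $Q$ satisfy $\mu_v(3Q)>\delta^{-\varepsilon}r^s$. So the event that $z$ lies in such a cube is negligible. There are $\lessapprox1$ dyadic scales in $[\delta,1]$, so $M$ is tame. The integral bound follows by summing over dyadic annuli.

(ii) Suppose $\{z\in S(v)\}$ is large, where $S(v)$ consists of $N$ cubes of side $r$. The event stays large after we impose $\mu_v(B(z,r))\le Kr^s$, for some $K\lessapprox1$. The points of $S(v)$ satisfying this inequality have $\mu_v$-measure $O(NKr^s)$. Hence $1\lessapprox Nr^s$. ∎

Call $x,y$ *weakly independent given $v$* if the law of $(v,x,y)$ is
$$\lessapprox\lambda(dv)\,\mu_v(dx)\,\nu_v(dy)\tag{2}$$
for some probability measures $\lambda,\mu_v,\nu_v$. This property survives refinement. Like exact conditional independence, it also survives replacing $x,y$ by $f(v,x),g(v,y)$, and adjoining $f(v,x)$ to $v$.

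**Lemma 2.2.** *Assume (2). If $y$ is $(N,r)$-covered given $(v,x)$ on a large event $E$, then it is $(N',r)$-covered given $v$ on a large subevent, with $N'\lessapprox N$. In particular, $D(y\mid v,x)\ge D(y\mid v)$.*

*Proof.* Let $K$ be the constant in (2), let $S(v,x)$ be the given cover, and put $\theta=P(E)/(2K)$. Let $S'(v)$ be the union of the $r$-cubes of $\nu_v$-mass at least $\theta/N$. There are at most $N/\theta$ such cubes, and $P(y\in S(v,x)\setminus S'(v))\le K\theta=P(E)/2$. ∎

A *configuration* in $\mathbb R^d$ is a triple $(w,x,y)$ in which $x,y\in\mathbb R^d$ are weakly independent given $w$, $|x|,|y|\lessapprox1$, and $|x-y|\gtrapprox1$. We write
$$e=\pi_x(y),\qquad a=D(e\mid w,x),\qquad b=D(e\mid w,y).$$
The configuration has *type $(s,t)$* if $D(x\mid w)\ge s$ and $D(y\mid w)\ge t$. It is *$k$-transversal* if $1/\operatorname{dist}(x,H)$ is tame for every $k$-plane $H=H(w,y)$ containing $y$. Its *reversal* is $(w,y,x)$; reversing swaps $s$ with $t$ and $a$ with $b$.

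**Lemma 2.3.** *If $a>k-1$, then the reversal is $k$-transversal.*

*Proof.* Let $H=H(w,x)$ be a $k$-plane through $x$, and fix $0<\varepsilon<1$. On the event $\operatorname{dist}(y,H)<\delta^\varepsilon$, the direction $e$ is $(N,r)$-covered given $(w,x)$, with $r\sim\delta^\varepsilon$ and $N\lessapprox r^{-(k-1)}$. So this event is negligible. ∎

The core of the paper is the following statement.

**Theorem D.** *If $s,t>0$, every $k$-transversal configuration of type $(s,t)$ satisfies $a\ge F_k(s,t)$.*

**The standard reduction.** To prove a bound $a\ge f$, we suppose that $e$ is $(N,r)$-covered given $(w,x)$ on a large event, and show that $N\gtrapprox r^{-f}$. This is trivial if $r\gtrapprox1$. Otherwise $\delta\le r\le\delta^c$ for a fixed $c>0$. Replacing $\delta$ by $r$ then preserves the meaning of $\lessapprox$ and decreases no quantity $D(\cdot\mid\cdot)$. After refining and dilating, we may therefore assume that $|x|,|y|\le1$ and
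$$e\in S(w,x)\ \text{ almost surely, where $S(w,x)$ is a union of at most $N$ dyadic $\delta$-cubes.}\tag{3}$$
We must show that $N\gtrapprox\delta^{-f}$. Further refinements preserve (3), weak independence, transversality and all lower bounds for $D$. The letters $a,b$ keep their original values, which remain lower bounds.

## 3. The Furstenberg step

A family $\mathcal P$ of dyadic $\delta$-squares in $[0,1)^2$ is a *$(\delta,t,C)$-set* if each ball of radius $r\in[\delta,1]$ meets at most $Cr^t|\mathcal P|$ of them. A *tube* is such a square in the (slope, intercept) parameter space. It *meets* a square if one of its lines does.

**Theorem (Ren–Wang [RW, Theorem 4.1]).** *Given $b\in(0,1]$, $t\in(0,2]$ and $\varepsilon>0$, there is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal P\neq\emptyset$ be a $(\delta,t,\delta^{-\eta})$-set. For each $q\in\mathcal P$, let $\mathcal T(q)$ be a $(\delta,b,\delta^{-\eta})$-set of $M$ tubes meeting $q$. Then*
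$$\Big|\bigcup_q\mathcal T(q)\Big|\ge M\delta^{\varepsilon-\min\{t,(t+b)/2,1\}}.$$

**Proposition 3.1.** *If a configuration has $D(y\mid w)\ge t>0$ and $b>0$, then $a\ge f:=\min\{t,(t+b)/2,1\}$.*

*Proof.* Make the standard reduction.

**The case $d=2$.** Here $t\le2$ and $b\le1$ automatically. After a refinement and a similarity, $x,y\in[\frac12,\frac34]^2$ and the line $xy$ has slope in $[\frac14,\frac12]$. Let $q$ be the $\delta$-square containing $y$, and let $T$ be the tube containing this line.

Write $P_w$ for probability conditional on $w$. Write $P_w(T)$, $P_w(q)$, $P_w(q,T)$ for the probabilities of the realised values. All three exceed $\delta^5$ outside a negligible event. Note also that $D(e\mid w,q)\ge b$. By pigeonholing and Lemma 2.1(i), there are numbers $\alpha,\beta,\gamma$ and a large event $E$ on which:

* $P_w(T)\sim\alpha$, $P_w(q)\sim\beta$ and $P_w(q,T)\sim\gamma$;
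* the law of $y$ given $w$ assigns mass $\lessapprox r^t$ to $B(y,r)$, for all $r\ge\delta$;
* the law of $e$ given $(w,q)$ assigns mass $\lessapprox r^b$ to $B(e,r)$, for all $r\ge\delta$.

Choose a value of $w$ with $P_w(E)\ge P(E)$. Let $\mathcal P$ be the set of $q$ with $P_w(E\mid q)\ge P(E)/2$. Let $\mathcal T(q)$ be the set of $T$ with $P_w(E,q,T)>0$. Then
$$|\mathcal P|\approx1/\beta,\qquad|\mathcal T(q)|\approx\beta/\gamma,\qquad\Big|\bigcup_q\mathcal T(q)\Big|\lesssim1/\alpha.$$
An $r$-ball meets $\lessapprox r^t/\beta$ members of $\mathcal P$, and $\lessapprox r^b\beta/\gamma$ members of $\mathcal T(q)$. Trim the families $\mathcal T(q)$ to a common size $\approx\beta/\gamma$ and apply the Ren–Wang theorem. We obtain
$$\frac{\gamma}{\alpha\beta}\gtrapprox\delta^{-f}.\tag{4}$$

Now let $w$ be random again. By (3), $T$ takes $O(N)$ values given $(w,x)$. For each value with $P_w(T)\sim\alpha$, there are $O(\alpha/\gamma)$ squares $q$ with $P_w(q,T)\sim\gamma$. So on $E$, the point $y$ is $(O(N\alpha/\gamma),\delta)$-covered given $(w,x)$.

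By Lemma 2.2, on a large subevent $y$ lies in one of $\lessapprox N\alpha/\gamma$ squares determined by $w$. Only squares with $P_w(q)\sim\beta$ occur on $E$. Hence $1\lessapprox N\alpha\beta/\gamma$, and (4) gives $N\gtrapprox\delta^{-f}$.

**The case $d>2$.** Refine so that $e$ lies in a cap of diameter $1$. Let $A$ be a $2\times d$ matrix, independent of $(w,x,y)$, with independent entries uniform in $[-1,1]$. Its law is $\lesssim$ the standard Gaussian law, so
$$P(|Az|\le r)\lesssim\frac{r^2}{|z|^2},\qquad P(|Az\wedge Az'|\le r)\lesssim\frac r{|z\wedge z'|}.$$
Put $t'=\min\{t,2\}$, $b'=\min\{b,1\}$ and $\bar e=Ae/|Ae|$. Replacing $(t,b)$ by $(t',b')$ does not change $f$.

Let $\nu$ be the law of $y$ given $w$, and let $\omega$ be the law of $e$ given $(w,y)$. Let $\bar\nu,\bar\omega$ be their images under $y\mapsto Ay$ and $e\mapsto\bar e$. For $r\ge\delta$, averaging over $A$ gives
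$$\mathbb E_A\,\bar\nu(B(Ay,r))\lesssim r^{t'}\!\int\frac{d\nu(y')}{(|y-y'|+\delta)^{t'}},\qquad
\mathbb E_A\,\bar\omega(B(\bar e,r))\lesssim r^{b'}\!\int\frac{d\omega(e')}{(|e-e'|+\delta)^{b'}}.$$
Both integrals are tame by Lemma 2.1(i). By Lemma 2.1(ii), $D(Ay\mid w,A)\ge t'$ and $D(\bar e\mid w,A,y)\ge b'$.

Refine so that $|Ae|\gtrsim1$. Then $((w,A),Ax,Ay)$ is a planar configuration, so $D(\bar e\mid w,A,Ax)\ge f$. The variables $x$ and $\bar e$ are weakly independent given $(w,A,Ax)$. Hence $D(\bar e\mid w,A,x)\ge f$ by Lemma 2.2. By (3), $\bar e$ is $(O(N),\delta)$-covered given $(w,A,x)$. Thus $N\gtrapprox\delta^{-f}$. ∎

## 4. Projecting from a second centre

**Proposition 4.1.** *Consider a $k$-transversal configuration of type $(s,t)$, with $s,t>0$.*

(i) *We have $a\ge t/2$.*

(ii) *If $k\ge2$ and Theorem D holds for $k-1$ in all ambient dimensions, then $2a\ge t+F_{k-1}(s,a)$.*

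*Proof.* Make the standard reduction.

**Step 1: the second centre.** Let $p$ be a conditionally independent copy of $x$ given $(w,y)$. We claim:

* **(T1)** $1/\operatorname{dist}(x,H)$ is tame for every $k$-plane $H=H(w,y,p)$ containing $y$.
* **(T2)** $1/\operatorname{dist}(p,H)$ is tame for every $k$-plane $H=H(w,y,x)$ containing $y$.

Indeed, $p$ can be realised as a function of $(w,y)$ and a uniform variable independent of $(w,x,y)$. If (T1) failed, then by Fubini we could freeze that variable and contradict transversality. The proof of (T2) is symmetric.

Write the law of $(w,x,y)$ as $g\,\lambda(dw)\mu_w(dx)\nu_w(dy)$ with $g\lessapprox1$. Put $\bar g(w,y)=\int g\,d\mu_w$. The law of $(w,p,x,y)$ has density $g(w,p,y)g(w,x,y)/\bar g(w,y)$ with respect to
$$\lambda(dw)\,\mu_w(dp)\,\mu_w(dx)\,\nu_w(dy).\tag{5}$$
The event $\bar g\ge\frac12$ has probability at least $\frac12$. After refining to it, the law of $(w,p,x,y)$ is $\lessapprox$ the measure (5).

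Apply (T1) to a plane containing $p$ and $y$, and recall that $|p-y|\gtrapprox1$. We may then refine so that the triangle $pxy$ has area $\gtrapprox1$. Its sides and the sines of its angles are all $\approx1$.

Put $v=(w,p,x)$, $e_1=\pi_x(y)$ and $e_2=\pi_p(y)$. Then $e_1\in S(w,x)$ and $e_2\in S(w,p)$. Given $v$, the point $y$ is a function of $(e_1,e_2)$ with Lipschitz constant $\lessapprox1$. By Lemma 2.2,
$$D(y\mid v)\ge t.\tag{6}$$
Hence $N^2\gtrapprox\delta^{-t}$. This proves (i), and in particular $a>0$.

**Step 2: the configuration seen from $p$.** Assume the hypothesis of (ii). By averaging over unit vectors $u$, we may choose a non-random $u$ and refine so that $u\cdot\pi_p(x)$ and $u\cdot\pi_p(y)$ each have constant sign and absolute value $\gtrsim1$. Set
$$w'=(w,p),\qquad x'=\frac{x-p}{u\cdot(x-p)},\qquad y'=\frac{y-p}{u\cdot(y-p)}.$$
The points $x',y'$ lie in $\{z:u\cdot z=1\}\cong\mathbb R^{d-1}$. They are bi-Lipschitz functions of $\pi_p(x)$ and $\pi_p(y)$ respectively. The area bound gives $|x'-y'|\gtrapprox1$. By the domination by (5), $(w',x',y')$ is a configuration in $\mathbb R^{d-1}$. It has the following three properties.

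First, $D(y'\mid w')\ge a$. This is because, before the refinements, $(w,p,y)$ had the same law as $(w,x,y)$.

Second, $D(x'\mid w')\ge\min\{s,k-1\}$. Indeed, $(w,p,x)$ is a configuration of type $(s,s)$. It is $(k-1)$-transversal by (T2), since every $(k-1)$-plane lies in a $k$-plane through $y$. Theorem D for $k-1$ gives $D(\pi_p(x)\mid w,p)\ge F_{k-1}(s,s)=\min\{s,k-1\}$.

Third, $(w',x',y')$ is $(k-1)$-transversal. Let $H'=H'(w',y')$ be a $(k-1)$-plane in $\{u\cdot z=1\}$ containing $y'$. Then $H=p+\operatorname{span}H'$ is a $k$-plane containing $y$, and $\operatorname{dist}(x,H)\lesssim\operatorname{dist}(x',H')$. Now apply (T1).

Let $e'=\pi_{x'}(y')$ and $f=F_{k-1}(\min\{s,k-1\},a)=F_{k-1}(s,a)$. A second application of Theorem D for $k-1$ gives $D(e'\mid w',x')\ge f$. The variables $x$ and $e'$ are weakly independent given $(w',x')$. So Lemma 2.2 yields
$$D(e'\mid v)\ge f.\tag{7}$$

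**Step 3: counting.** We have
$$y'-x'=\frac{e_2}{u\cdot e_2}-x'=\frac{|y-x|}{u\cdot(y-p)}\,\big(e_1-(u\cdot e_1)x'\big).$$
The scalar factor on the right has constant sign and absolute value $\approx1$. Therefore, given $v$, the direction $e'$ is a function of $e_1$ alone, and also a function of $e_2$ alone. Both functions have Lipschitz constant $\lessapprox1$.

Given $v$, call a $\delta$-cube for $e_i$ and a $\delta$-cube for $e'$ *compatible* if they occur together with positive conditional probability. Each cube for $e_i$ is compatible with $\lessapprox1$ cubes for $e'$.

Fix $\varepsilon>0$. Call a cube for $e'$ *rich* if it is compatible with more than $L=N\delta^{f-\varepsilon}$ cubes for $e_2$. There are $\lessapprox N/L=\delta^{\varepsilon-f}$ rich cubes. By (7), the event that $e'$ lies in a rich cube is negligible.

Outside that event, there are at most $N$ choices for the cube of $e_1$, then $\lessapprox1$ choices for the cube of $e'$, and then at most $L$ choices for the cube of $e_2$. So $y$ lies in one of $\lessapprox NL$ cubes determined by $v$. By (6),
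$$N^2\delta^{f-\varepsilon}\gtrapprox\delta^{-t}.$$
Since $\varepsilon$ is arbitrary, $N\gtrapprox\delta^{-(t+f)/2}$. ∎

## 5. Slicing, and the proof of Theorem D

**Proposition 5.1.** *If a configuration has type $(s,t)$ and $s,t,a,b>k-1$, then $a\ge f:=\min\{t,(s+t)/2,k\}$.*

*Proof.* We use induction on $k$.

For $k=1$, apply Proposition 3.1 to the configuration and to its reversal:
$$a\ge\min\{t,\tfrac{t+b}2,1\},\qquad b\ge\min\{s,\tfrac{s+a}2,1\}.$$
Put $\sigma=\min\{a,b\}$ and $\tau=\min\{s,t,1\}$. These inequalities give $\sigma\ge\min\{\tau,(\tau+\sigma)/2\}$, so $\sigma\ge\tau$. Hence $a\ge\min\{t,(t+\tau)/2,1\}=f$.

Now let $k\ge2$, so that $\sigma=\min\{a,b\}>k-1\ge1$. Make the standard reduction. Refine so that $x\in B_1$ and $y\in B_2$, where $B_1,B_2$ are non-random balls of radius $\rho\approx1$ at distance at least $10\rho$. Let $\lambda,\mu_w,\nu_w$ be as in (2). By restricting and renormalising, we may assume that $\mu_w$ lives on $B_1$ and $\nu_w$ on $B_2$.

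**A random slice.** Let $dh$ be normalised Lebesgue measure on the affine functions $h:\mathbb R^d\to\mathbb R$ whose coefficient vector lies in the unit ball of $\mathbb R^{d+1}$. Put $W_h=\{|h|\le\delta\}$. Let $V(z_1,\dots,z_j)$ be the measure of the set of $h$ with $z_1,\dots,z_j\in W_h$. It is $\lesssim\delta^j/|(z_1,1)\wedge\dots\wedge(z_j,1)|$. Thus, for bounded $z,z'$ and for $x\in B_1$, $y,y'\in B_2$,
$$V(z)\lesssim\delta,\qquad V(z,z')\lesssim\frac{\delta^2}{|z-z'|+\delta},\qquad V(x,y,y')\lessapprox\frac{\delta^3}{|\pi_x(y)-\pi_x(y')|+\delta}.\tag{8}$$
The last bound also holds with $B_1,B_2$ interchanged. Moreover, $V(x,y)\gtrsim\delta^2$.

Given $(w,x,y)$, choose $h$ uniformly subject to $x,y\in W_h$. Put
$$\mu_{w,h}=\delta^{-1}\mu_w|_{W_h},\qquad\nu_{w,h}=\delta^{-1}\nu_w|_{W_h}.$$
The law of $(w,h,x,y)$ is
$$\lessapprox\lambda(dw)\,dh\,\mu_{w,h}(dx)\,\nu_{w,h}(dy).\tag{9}$$

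**Directions in the slice.** By (8), for $\delta\le r\le2$,
$$\mathbb E\big[(\pi_x\nu_{w,h})(B(e,r))\mid w,x,y\big]\lessapprox\int_{B(e,r)}\frac{d(\pi_x\nu_w)(e')}{|e-e'|+\delta}.$$
By Lemma 2.1(i), $r^{1-\sigma}(\pi_x\nu_{w,h})(B(e,r))$ is therefore tame. The measure $\lambda(dw)\,dh\,\mu_{w,h}(dx)$ has mass $O(1)$. So (9), Lemma 2.1(ii) and symmetry give
$$D(e\mid w,h,x)\ge\sigma-1,\qquad D(e\mid w,h,y)\ge\sigma-1.\tag{10}$$
Taking $r=2$ shows that the total mass of $\nu_{w,h}$ is tame. By symmetry, so is that of $\mu_{w,h}$.

**Points in the slice.** Using Lemma 2.1(i), refine so that these two masses and the two quantities
$$M(w,x)=\sup_{r\ge\delta}r^{-s}\mu_w(B(x,r)),\qquad\sup_{r\ge\delta}r^{-t}\nu_w(B(y,r))$$
are all at most some $K\lessapprox1$. Then (9) holds with the indicator of these conditions inserted. Consequently $x,y$ are weakly independent given $(w,h)$, and the law of $(w,h,x)$ is
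$$\lessapprox\mathbf 1_{\{M(w,x)\le K\}}\,\lambda(dw)\,dh\,\mu_{w,h}(dx).\tag{11}$$
By (11) and (8), for $\delta\le r\le1$,
$$\mathbb E\,\mu_{w,h}(B(x,r))\lessapprox\int\lambda(dw)\int_{M\le K}\mu_w(dx)\int_{B(x,r)}\frac{\mu_w(dx')}{|x-x'|+\delta}\lessapprox r^{s-1}.$$
Lemma 2.1(ii) gives $D(x\mid w,h)\ge s-1$. Likewise $D(y\mid w,h)\ge t-1$.

Together with (10), this shows that the configuration $((w,h),x,y)$ satisfies the hypotheses with $k-1,s-1,t-1$ in place of $k,s,t$. By induction,
$$D(e\mid w,h,x)\ge f-1.\tag{12}$$

**Counting.** Since $x,y\in W_h$, we have $|\nabla h\cdot e|\le\delta/\rho$. Let $N(w,h,x)$ be the number of cubes of $S(w,x)$ that contain a unit vector $e'$ with $|\nabla h\cdot e'|\le\delta/\rho$. For a given cube and a given $x$, the set of $h$ for which the cube is counted and $x\in W_h$ has measure $\lessapprox\delta^2$. So (11) gives
$$\mathbb E\,N(w,h,x)\lessapprox\delta^{-1}\cdot N\delta^2=N\delta.$$
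By Markov's inequality, $e$ is $(N',\delta)$-covered given $(w,h,x)$ on a large event, with $N'\lessapprox N\delta$. By (12), $N\delta\gtrapprox\delta^{1-f}$, as required. ∎

**Proof of Theorem D.** We use induction on $k$.

Let $k=1$. Proposition 4.1(i) gives $a>0$. By Lemma 2.3 the reversal is $1$-transversal, so $b>0$ as well. Now apply Proposition 5.1.

Let $k\ge2$. By Proposition 4.1(ii), $2a\ge t+F_{k-1}(s,a)$. Depending on which term attains the minimum in $F_{k-1}(s,a)$, we get $a\ge t$, or $2a\ge t+k-1$, or
$$(m+2)a\ge(m+1)t+\max\{s,k-1-m\}\quad\text{for some }1\le m\le k-1.$$
That is,
$$a\ge\min\Big\{t,\ \frac{t+k-1}2,\ \min_{2\le m\le k}\frac{mt+\max\{s,k-m\}}{m+1}\Big\}.\tag{13}$$
If $s\le k-1$, the right side is at least $F_k(s,t)$. If $s>k-1\ge t$, it equals $t$.

Finally, suppose $s,t>k-1$. Then (13) gives $a>k-1$. By Lemma 2.3 the reversal is $k$-transversal, and (13) applied to the reversal gives $b>k-1$. Proposition 5.1 completes the proof. ∎

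## 6. Hausdorff dimension

Given a measure $\mu$, call a pair $(x,y)$ *good* if for some $j\in\mathbb N$,
$$\mu(H^{(r)})\le r^{1/j}\quad\text{for all $r\le1/j$ and all $k$-planes $H$ with }y\in H,\ x\in H^{(r)}.\tag{14}$$

**Proposition 6.1.** *Let $\mu$ be $s$-Frostman and $\nu$ be $t$-Frostman, with $s,t>0$. Suppose that $\mu\times\nu$-almost every pair is good. Then for $\mu$-almost every $x$, we have $\dim\pi_xY\ge F_k(s,t)$ for every Borel set $Y$ with $\nu(Y)>0$.*

*Proof.* Fix $j$ and $0<\sigma<F_k(s,t)$. Let $G$ be the closed set of pairs satisfying (14) and $|x-y|\ge1/j$. For dyadic $r$, let $E_r$ be the set of $(x,y)\in G$ for which the dyadic $r$-cube containing $\pi_x(y)$ has $\pi_x\nu$-measure greater than $r^\sigma$.

We claim that $\sum_r(\mu\times\nu)(E_r)<\infty$. If not, then $(\mu\times\nu)(E_\delta)\ge(\log1/\delta)^{-2}$ along some sequence $\delta\to0$. Let $(x,y)$ have law $\mu\times\nu$ conditioned on $E_\delta$, and let $w$ be constant. This is a configuration of type $(s,t)$.

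For any choice of $k$-planes $H(y)\ni y$, (14) gives $P(x\in H(y)^{(r)})\lessapprox r^{1/j}$ for $r\le1/j$. So the configuration is $k$-transversal. But $e$ is $(\delta^{-\sigma},\delta)$-covered given $x$. This contradicts Theorem D and proves the claim.

Apply the Borel–Cantelli lemma, and let $j\to\infty$ and $\sigma\to F_k(s,t)$. For $\mu$-almost every $x$, the measure $\pi_x\nu$ has lower dyadic local dimension at least $F_k(s,t)$ almost everywhere. The mass distribution principle finishes the proof. ∎

**Proof of Theorem B.** We may assume $\dim Y>0$. For $0<t<\dim Y$, take a $t$-Frostman measure $\nu$ supported in $Y$. By (1), every pair $(x,y)$ with $y\in Y$ is good. Apply Proposition 6.1 and let $t\to\dim Y$ along a sequence. ∎

The next lemma is a version of [S, Proposition B.1], which extends an argument of Orponen [O]; see also [R, §7]. We include a proof.

**Lemma 6.2.** *Let $\mu,\nu$ be Frostman measures with exponents greater than $k-1$. If $\nu$ vanishes on every $k$-plane, then $\mu\times\nu$-almost every pair is good.*

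*Proof.* We work inside a fixed ball containing both supports. For some $\kappa>0$, both measures give mass $O(r^\kappa)$ to the $r$-neighbourhood of any $(k-1)$-plane.

Use the standard metric on $k$-planes. If $H,H'$ are at distance at least $\theta$, then $H^{(r)}\cap H'^{(r)}$ lies within $O(r/\theta)$ of a $(k-1)$-plane. Indeed, this is trivial unless $r\ll\theta$ and the intersection is non-empty, and in that case the planes make an angle $\gtrsim\theta$.

Put $\eta=\kappa/10$ and $r_n=2^{-5^n}$. Call $H^{(r_n)}$ a *heavy $n$-plate* if its $\mu$-measure is at least $r_n^\eta$. Write $r=r_n$, and choose a maximal $r^{1/2}$-separated family $H_1,\dots,H_J$ among the central planes of heavy $n$-plates. The corresponding plates have pairwise intersections of $\mu$-measure $O(r^{\kappa/2})$. Hence $J\le2r^{-\eta}$ for large $n$: otherwise, by inclusion–exclusion, the union of $\lceil2r^{-\eta}\rceil$ of them would have measure greater than $1$.

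Suppose $y$ lies in two heavy $n$-plates whose central planes are at least $r^{1/4}$ apart. Then $y\in H_i^{(Cr^{1/2})}\cap H_{i'}^{(Cr^{1/2})}$ for some $H_i,H_{i'}$ at distance $\gtrsim r^{1/4}$. Such points $y$ have $\nu$-measure $O(r^{\kappa/4-2\eta})$, which is summable in $n$.

Let $U_n(y)$ be the union of the heavy $n$-plates containing $y$. By Borel–Cantelli, for $\nu$-almost every $y$ and all large $n$, there is a $k$-plane $H$ within $r_n$ of $y$ such that
$$U_n(y)\subset H^{(Cr_n^{1/4})}\subset H^{(r_{n-1})}.\tag{15}$$
If $H^{(r_{n-1})}$ is a heavy $(n-1)$-plate, then $U_n(y)\subset U_{n-1}(y)$. Otherwise $\mu(U_n(y))<r_{n-1}^\eta$. In both cases $\mu(U_n(y)\setminus U_{n-1}(y))\le r_{n-1}^\eta$.

Distinct $k$-planes meet in $\mu$-null sets, so only countably many have positive $\mu$-measure. By hypothesis, $\nu$-almost every $y$ lies on none of them. For such $y$, (15) and compactness give $\mu(U_n(y))\to0$. Therefore
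$$\mu\Big(\bigcup_{n\ge N}U_n(y)\Big)\le\mu(U_N(y))+\sum_{n\ge N}r_n^\eta\longrightarrow0.$$
So almost every pair satisfies $x\notin U_n(y)$ for all large $n$. For such a pair and such $n$, suppose $r_{n+1}<r\le r_n$, $y\in H$ and $x\in H^{(r)}$. Then $H^{(r_n)}$ is not heavy, so $\mu(H^{(r)})\le r_n^\eta\le r^{\eta/5}$. ∎

**Proof of Theorem A.** We may assume $\dim Y>0$. Since $\dim X>k-1$, at most one $k$-plane contains $X$. If there is one, remove it from $Y$; this does not change $\dim Y$.

Take $k-1<s<\dim X$ and $0<t<\dim Y$. Let $\mu$ and $\nu$ be $s$- and $t$-Frostman measures supported in $X$ and $Y$. It suffices to find $x\in X$ with $\dim\pi_xY\ge\min\{t,(s+t)/2,k\}$. There are three cases.

* Suppose $t\le k-1$. Then $k\ge2$, and $\mu$ satisfies (1) for $(k-1)$-planes. Theorem B gives the lower bound $F_{k-1}(s,t)=t$.
* Suppose $\nu(H)>0$ for some $k$-plane $H$. Then there is a point $x\in X\setminus H$. The map $\pi_x$ is locally bi-Lipschitz on $H$, so $\dim\pi_xY\ge t$.
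* In the remaining case, apply Lemma 6.2 and Proposition 6.1. ∎

**Proof of the Corollary.** Write $y=(y',y_d)$. For $\theta\in\mathbb R^{d-1}$, let $P_\theta y=y'-y_d\theta$, the projection along $(\theta,1)$. After localising, rotating and translating, we may assume that $E\subset[0,1]^d$. We may also regard $\mu$ as a compactly supported measure in the variable $\theta$, with power decay near $(k-1)$-planes.

Consider the projective map $\Psi(y)=(y',1)/(y_d+10)$. It satisfies
$$\Psi(y)-(\theta,0)=\frac{(P_\theta y-10\theta,\ 1)}{y_d+10}.$$
Hence
$$\dim\pi_{(\theta,0)}\Psi(E)=\dim P_\theta E.\tag{16}$$
Points of $\Psi([0,1]^d)$ have last coordinate $\sim1$. Let $H$ be a $k$-plane through such a point. If $H$ passes close to the bounded set $\operatorname{spt}\mu\times\{0\}$, then it makes an angle $\gtrsim1$ with $\mathbb R^{d-1}\times\{0\}$. So $H^{(r)}\cap(\operatorname{spt}\mu\times\{0\})$ lies within $O(r)$ of a $(k-1)$-plane. Thus (1) holds, and Theorem B applies. ∎

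## 7. Sharpness

The examples are variants of the lattice construction of Kaufman and Mattila [KM].

**Lemma 7.1.** *For each $i\ge1$, let $f_{i,\delta}\ge0$ be continuous functions on $[0,1]^l$ with $f_{i,\delta}\,dz\to dz$ weakly as $\delta\to0$. Suppose that $\int_{L^{(r)}}f_{i,\delta}\le C_ir^{\alpha'}$ for all small $\delta$, all $r\le1$ and all points $L$. Let $0\le\alpha<\alpha'$. If each $\delta_i$ is small enough in terms of the earlier ones, then $\bigcap_i\operatorname{spt}f_{i,\delta_i}$ supports an $\alpha$-Frostman measure.*

*If a power bound of the same form also holds for hyperplanes $L$, the measure can be chosen to have power decay near hyperplanes as well.*

*Proof.* Let $\mu_0$ be Lebesgue measure on the cube, and put $\mu_i=f_{i,\delta_i}\mu_{i-1}$. The density of $\mu_{i-1}$ is continuous and bounded. So there is $r_i\in(0,1)$, independent of $\delta_i$, such that $\mu_i(L^{(r)})\le r^\alpha$ for $r\le r_i$.

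As $\delta_i\to0$, we have $\mu_i\to\mu_{i-1}$ weakly. The convergence is uniform on convex sets, because the limit is absolutely continuous. Take $\delta_i$ so small that the two measures differ by at most $4^{-i}r_i^\alpha$ on convex sets.

By induction, $\mu_i(L^{(r)})\le(C+\sum_{j\le i}4^{-j})r^\alpha$, and the mass of $\mu_i$ lies in $[\frac23,\frac43]$. Take a normalised weak limit. Hyperplanes are handled in the same way, simultaneously. ∎

We use two families of densities. Let $\phi_\delta$ be a continuous probability density on $\mathbb R^l$, supported in $B(0,\delta)$ and bounded by $O(\delta^{-l})$.

**Lattices.** For $0<\alpha\le l$, put $N=\lceil\delta^{-\alpha/l}\rceil$. Place mass $N^{-l}$ at each point of $N^{-1}\mathbb Z^l$ and convolve with $\phi_\delta$. Call the result $\Lambda_\delta^{l,\alpha}$.

It converges weakly to $1$ on cubes, and it gives mass $O(r^\alpha)$ to $r$-balls for $r\le1$. Bounded parts of its support are covered by $O(\delta^{-\alpha})$ balls of radius $\delta$. We set $\Lambda_\delta^{0,0}=1$.

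**Rationals.** For $0<\sigma\le1$, put $Q=\delta^{-\sigma/(m+1)}$. For a prime $q\in[Q,2Q]$, place mass $q^{-m}$ at each point $z/q$ with $z\in\mathbb Z^m$ and $q\nmid z_1$. Average over these primes and convolve with $\phi_\delta$. The result $\Gamma_\delta^{m,\sigma}$ also converges weakly to $1$ on cubes.

An $r$-ball with $r\ge1/Q$ has mass $O(r^m)$. Atoms with different denominators have first coordinates $\gtrsim Q^{-2}$ apart. So for $\delta\le r\le1/Q$, an $r$-ball has mass
$$\lesssim(1+rQ^2)\,Q^{-m-1}\log Q\lesssim r^\sigma\log(2/r).$$
The bound on $\phi_\delta$ extends the last estimate to $r<\delta$.

Within the unit cube, the $r$-neighbourhood of a hyperplane has mass $\lesssim\min\{r+1/Q,\ r/\delta\}$. Using the first bound for $r\ge\delta^2$ and the second for $r<\delta^2$, this is $O(r^{\sigma/(2m+2)})$.

**Proof of Theorem C.** Let $\varepsilon$ be small, and put $\Phi=\max\{F_k(s,t),t-1\}$. It suffices to obtain the bound $\Phi+2\varepsilon$. We distinguish two cases.

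*Case 1: $F_k(s,t)=\min\{t,k\}$.* Put $m=k$ and $j=0$.

*Case 2: $F_k(s,t)<\min\{t,k\}$.* Let $m$ attain the minimum in the definition of $F_k$, and put $j=k-m$. Then $\max\{s,j\}<t<k+1$. We also have $s<j+1$. Indeed, suppose $s\ge j+1$. If $m\ge2$, the term with index $m-1$ would be smaller. If $m=1$, the minimum would exceed $k$. Put $\sigma=(s-j)_++\varepsilon\le1$.

In both cases, write $y=(y^1,y^2,y^3,y_d)\in\mathbb R^m\times\mathbb R^j\times\mathbb R^{d-k-1}\times\mathbb R$, and set
$$\tau=\min\{t-j+\varepsilon,\ m+1\},\qquad\zeta=\min\{(t-k-1)_++\varepsilon,\ d-k-1\},\qquad\xi=(t-1)_++\varepsilon.$$
Then $t<\tau+j+\zeta\le t+2\varepsilon$.

Choose affinely independent points $p_0,\dots,p_d$ with last coordinates in $[2,3]$. Let $\Pi_l(y)=(y'-p_l')/(y_d-p_{l,d})$ be the central projection from $p_l$. Consider the following $d+2$ families of densities on $[0,1]^d$:
$$\Lambda_\delta^{m+1,\tau}(y^1,y_d)\,\Lambda_\delta^{d-k-1,\zeta}(y^3),\qquad\Lambda_\delta^{d-1,\xi}(\Pi_ly)\quad(0\le l\le d).$$
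Each map $y\mapsto(\Pi_ly,y_d)$ is a diffeomorphism near the cube. So all these families converge weakly to $1$. They satisfy ball estimates with exponents $\tau+j+\zeta>t$ and $\xi+1>t$ respectively.

Apply Lemma 7.1, cycling through the families. We obtain a compact set $E$ with $\dim E\ge t$ and
$$\dim\Pi_lE\le\xi\le\Phi+\varepsilon\qquad(0\le l\le d).$$

For $\theta=(\theta^1,\theta^2,0)\in\mathbb R^m\times\mathbb R^j\times\{0\}$, we have
$$P_\theta y=(y^1-y_d\theta^1,\ y^2-y_d\theta^2,\ y^3).$$
Covering $E$ at the stages that use the first family gives $\dim P_\theta E\le\min\{t+2\varepsilon,\ k+\zeta\}$. In Case 1 this is at most $\Phi+2\varepsilon$, and we take $\Theta=[0,1]^k$ with Lebesgue measure.

In Case 2, apply Lemma 7.1 also to $\Gamma_\delta^{m,\sigma}$, choosing one sequence $\delta_i$ that works for both constructions. This gives a compact set $\Theta_1\subset[0,1]^m$ supporting an $(s-j)_+$-Frostman measure with power decay near hyperplanes. Let $\Theta=\Theta_1\times[0,1]^j$, with the product measure. This measure is $s$-Frostman. By Fubini, it has power decay near hyperplanes of $\mathbb R^k$.

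Let $\theta\in\Theta$, and consider a stage $\delta=\delta_i$ that uses the first family. Then $\theta^1$ is within $\delta$ of some $z/q$ with $q\le2Q$. Also $(y^1,y_d)$ is within $\delta$ of $N^{-1}\mathbb Z^{m+1}$ for every $y\in E$, where $N=\lceil\delta^{-\tau/(m+1)}\rceil$. So $y^1-y_d\theta^1$ is within $O(\delta)$ of the lattice $N^{-1}(\mathbb Z^m+\mathbb Zz/q)$. This lattice has $O(QN^m)$ points in a bounded region. Therefore
$$\dim P_\theta E\le\frac{m\tau+\sigma}{m+1}+j+\zeta\le\frac{mt+\max\{s,j\}}{m+1}+2\varepsilon\le\Phi+2\varepsilon.$$

Finally, in both cases put
$$Y=\Psi(E),\qquad X=(\Theta\times\{0\})\cup\{\Psi(p_0),\dots,\Psi(p_d)\},$$
and let $\mu$ be the measure constructed on $\Theta\times\{0\}$. The projective map $\Psi$ preserves affine independence, so $X$ lies in no hyperplane. It also preserves the dimensions of the radial projections from the points $p_l$. Together with (16), this gives $\dim\pi_xY\le\Phi+2\varepsilon$ for every $x\in X$. Condition (1) follows as in the proof of the Corollary. ∎

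The pair $(E,\Theta)$ shows in the same way that the Corollary is sharp.
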